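\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Tor{\mathbb T}\def\Exp{\mathbb E}
\def\e{\epsilon}\def\be{\mathbf e}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\diag{\operatorname{diag}}\def\Tr{\operatorname{Tr}}

\begin{document}
\parskip=6pt

\title[Fermi gas in a random medium at long times]
{Boltzmann limit and quasifreeness for a weakly disordered Fermi gas
up to stretched exponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a homogeneous gas of non-interacting fermions on $\Z^d$, $d\ge2$, in a
Gaussian random potential of strength $\eta\ll1$. We prove that the linear
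Boltzmann equation describes the two-point function, in mean square and uniformly
for all times $t\le\exp(\eta^{-\kappa})$, where $\kappa=\kappa(d)>0$. Quasifree
initial states have quasifree limits on the same range. At later times, the
averaged momentum distribution follows the Boltzmann equation outside a set of
times of vanishing density. The main ingredient is a local law for the Anderson
model at distance $\exp(-\eta^{-\kappa})$ from the real axis.
\end{abstract}

\maketitle

\section{Introduction}

We consider fermions on $\Z^d$ with the Hamiltonian
\begin{equation}\label{Ham}
H_\omega=\int dp\,E(p)\,a_p^+a_p+\eta\sum_x\omega_x\,a_x^+a_x,
\qquad E(p)=\sum_{j=1}^d\cos(2\pi p_j),
\end{equation}
where the $\omega_x$ are independent standard Gaussians. The initial state is
translation invariant, with momentum distribution $F_0$. Chen and Sasaki
\cite{CS} proved that for $d\ge3$ and $t=T/\eta^2$, with $T$ fixed, the averaged
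momentum distribution converges as $\eta\to0$ to the solution of
\begin{equation}\label{Boltz}
\partial_TF_T(p)=2\pi\int du\,\delta(E(u)-E(p))\,\big(F_T(u)-F_T(p)\big).
\end{equation}
They also proved that quasifree initial states have quasifree limits, and they
predicted that the Fermi--Dirac distribution stays stationary on the diffusive
time scale.

We show that both of their theorems hold in every dimension $d\ge2$, without
averaging over the disorder, and uniformly for
\[
0\le t\le\exp(\eta^{-\kappa}).
\]
No time average is taken. In particular, once the gas has relaxed to the uniform
distribution on each energy shell, it shows no revival in this range. For
unrestricted $t$ we prove two further statements. Every equilibrium $F_0$,
including the Fermi sea, is asymptotically stationary uniformly in $t\in\R$. For
general $F_0$, the averaged two-point function follows \eqref{Boltz} for all but a
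vanishing fraction of the times in any interval of length $\gg\eta^{-2}$.

The natural final statement would be uniform convergence on $0\le t<\infty$ for
every $F_0$. We do not prove it: rare revivals after time $\exp(\eta^{-\kappa})$
are not excluded. Our proof stops there because it requires the potential to be
typical everywhere in the region which a particle can reach.

The kinetic limit for one particle goes back to Spohn \cite{Sp} and to Erd\H os
and Yau \cite{EY}; for the lattice and for self-averaging see \cite{Ch1,Ch2,Bu}.
Erd\H os, Salmhofer and Yau \cite{ESY} reached times slightly longer than
$\eta^{-2}$ in $d=3$. The longest time scales known to us for the dynamics of this
model are due to Black, Drogin and Hern\'andez \cite{BDH}. They prove a local law
and time-averaged diffusion for $d\ge2$, essentially up to $t=\eta^{-2-2/13}$ in
$d=2$ and $t=\eta^{-2-2/9}$ in $d=3$; see \cite{Fu} for block models. These works
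also describe spatial spreading, which we do not discuss. For two-dimensional
random band matrices, exponentially long scales are treated in \cite{LY}.

Our proof turns on the potential as a Brownian motion while the spectral parameter
moves towards the real axis. This method of characteristics comes from random
matrix theory, see \cite{vSW,YY}, and so does the equation for squared resolvent
entries \cite{EKYY}. The closest earlier work is the preprint \cite{OAI}, which
presents a proof of absolutely continuous spectrum on an interval near the band
edge, for uniformly distributed potentials in $d\ge3$. There the potential is
revealed digit by digit, a diagonal damping is reset self-consistently, and three
quantities are carried from scale to scale. They are the entrywise square of the
resolvent, the fourth moments of its rows (used earlier in \cite{BDH}), and the
graph Laplacian whose conductances are the squared moduli of its entries. We
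control the same three quantities, and \cite{OAI} has priority for this scheme.
We use no result from it.

What we add is a continuous-time version of the scheme, with a feedback term in
place of the resets. It applies in $d=2$ and at all regular energies, and it gives
a local law at every site. We then prove a bound for two different energies, and
show how it excludes revivals at individual times.

\section{Definition of the model}

Let $d\ge2$ and $\widehat f(p)=\sum_xe^{-2\pi ip\cdot x}f(x)$. We identify a
function on $\Tor^d$ with its Fourier multiplier, and write $\be_x$ for the
standard basis vectors. The one-particle Hamiltonian and its propagator are
\[
h=h_0+\eta\,\omega,\qquad h_0=E,\qquad U_t=e^{-ith}.
\]
We work in the thermodynamic limit, on the CAR algebra over $\ell^2(\Z^d)$, with
$a^+(f)=\sum_xf(x)a_x^+$ and $a(f)=a^+(f)^*$. The dynamics of \eqref{Ham} is
$a^+(f)\mapsto a^+(U_t^*f)$. A translation invariant state $\rho_0$ satisfies
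$\rho_0(a^+(f)a(g))=\langle g,F_0f\rangle$ for a measurable function
$0\le F_0\le1$. The evolved state thus satisfies
\begin{equation}\label{two}
\rho_t(a^+(f)a(g))=\langle g,U_tF_0U_t^*f\rangle .
\end{equation}

We define
\[
\nu(\alpha)=\int dp\,\delta(E(p)-\alpha),\qquad
\langle F\rangle(\alpha)=\frac1{\nu(\alpha)}\int dp\,\delta(E(p)-\alpha)F(p).
\]
The solution of \eqref{Boltz} is
\[
F_T=\langle F_0\rangle(E)+e^{-2\pi\nu(E)T}\big(F_0-\langle F_0\rangle(E)\big),
\]
and we put $\Omega_T(f;g)=\langle g,F_Tf\rangle$.

We call a compact set $I\subset(-d,d)\setminus\Z$ \emph{regular}. It contains no
critical value of $E$. Hence $m(z)=\int dp\,(E(p)-z)^{-1}$ extends smoothly from
the upper half plane to a neighborhood of $I$, where $\Im m=\pi\nu>0$.

\section{Statement of the main results}

\subsection{The Boltzmann limit}

\begin{theorem}\label{thm1}
For every $d\ge2$ there is $\kappa>0$ such that, for every translation invariant
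$\rho_0$ and all $f,g\in\ell^2(\Z^d)$,
\[
\lim_{\eta\to0}\ \sup_{0\le t\le\exp(\eta^{-\kappa})}
\Exp\,\big|\rho_t(a^+(f)a(g))-\Omega_{\eta^2t}(f;g)\big|^2=0 .
\]
\end{theorem}

\subsection{Quasifreeness}

\begin{theorem}\label{thm2}
Assume in addition that $\rho_0$ is number conserving and quasifree. Then for all
$n$ and all $f_j,g_j\in\ell^2(\Z^d)$,
\[
\rho_t\big(a^+(f_1)\cdots a^+(f_n)\,a(g_n)\cdots a(g_1)\big)
-\det\big[\Omega_{\eta^2t}(f_j;g_l)\big]_{j,l=1}^n\longrightarrow0
\]
in mean square as $\eta\to0$, uniformly for $0\le t\le\exp(\eta^{-\kappa})$.
\end{theorem}

\subsection{Arbitrarily long times}

\begin{theorem}\label{thm3}
Let $\rho_0$ be translation invariant.

{\rm(i)} If $F_0$ is a function of $E(p)$, then Theorems \ref{thm1} and \ref{thm2}
hold uniformly for all $t\in\R$, with $F_T=F_0$.

{\rm(ii)} For any $F_0$, and any $\ell=\ell(\eta)$ with $\eta^2\ell\to\infty$,
\[
\lim_{\eta\to0}\ \sup_{t_0\ge0}\ \frac1\ell\int_{t_0}^{t_0+\ell}dt\,
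\big|\Exp\,\rho_t(a^+(f)a(g))-\Omega_{\eta^2t}(f;g)\big|^2=0 .
\]
\end{theorem}

Part (i) covers the Fermi--Dirac distribution at every temperature, including
zero. In part (ii), $\ell$ may grow arbitrarily fast.

\subsection{The local law}

Given constants $a\in(0,1]$ and $\kappa>0$, we set
\[
\delta=\eta^{a/(10d)},\quad r=\eta^{-1/d},\quad t_*=\exp(\eta^{-\kappa}),\quad
L=\lceil t_*^2\rceil,\quad N=L^d .
\]
On the torus $\Lambda=(\Z/L\Z)^d$, let $V_s$ be the diagonal matrix whose entries
are independent standard Brownian motions, with filtration $\cF_s$. Let
$h_s=h_0+V_s$. At $s=\eta^2$ this is the periodic version of $h$.

We write $\circ$ for the entrywise product, $\diag$ for the diagonal part, and
$\|\cdot\|$ for the operator norm. The resolvents below are symmetric matrices, so
their imaginary parts may be taken entrywise. An event holds \emph{with high
probability} (w.h.p.) if it fails with probability $O(N^{-D})$ for every $D$.

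\begin{theorem}\label{thm4}
There are $a,\kappa$, depending only on $d$, with the following property. Let $I$
be regular, $B\ge1$, and $R(\alpha)=(h_s-\alpha-i\e)^{-1}$. For each $s\ge0$, the
following bounds hold w.h.p., uniformly in $s$, for all $\alpha,\alpha'\in I$ and
all $\e\ge1/(2t_*)$ with $\eta^2/B\le s+\e\le B\eta^2$.

{\rm(i)} For all $x,y\in\Lambda$ we have $|R_{xx}-m(\alpha)|\le C\delta$ and
$|R_{xy}|\le C|\log\eta|$. If $|x-y|>r$, then $|R_{xy}|\le C\delta$.

{\rm(ii)} If $\eta^2/B\le|\alpha-\alpha'|\le B\eta^2$, then
\[
\|\Im R(\alpha)\circ\Im R(\alpha')\|\le C\big(\eta^{-2}+\delta^{1/2}\e^{-1}\big).
\]
The constant $C$ depends only on $d$, $I$ and $B$.
\end{theorem}

By (i) and the Ward identity, $\sum_y|R_{xy}|^2=\Im R_{xx}/\e\le C/\e$. The Schur
test therefore bounds the norm in (ii) by $C/\e$ for all $\alpha,\alpha'\in I$.
Part (ii) improves on this when $\e\ll\eta^2$.

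\section{Proof of Theorem \ref{thm1}}

We assume Theorem \ref{thm4}, which is proved in Section \ref{sec-ll}.

\subsection{Reductions}\label{ss-red}

For a translation covariant random operator $X$, let $\tau(X)=\Exp X_{00}$ and
$\|X\|_\tau^2=\tau(X^*X)$. The state $\tau$ is tracial, and
$\Exp|X_{xy}|^2\le\|X\|_\tau^2$. On multipliers, $\|\cdot\|_\tau$ is the $L^2$
norm. We write $X(t)=U_tXU_t^*$. Duhamel's formula gives
$\|e^{ith}-e^{ith_0}\|_\tau\le\eta|t|$. Hence, for $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{cons}
\|\phi(h)-\phi(h_0)\|_\tau\le C_\phi\eta,\qquad
\sup_t\|\phi(h_0)(t)-\phi(h_0)\|_\tau\le 2C_\phi\eta .
\end{equation}

Let $\cJ$ be the space of real $J\in C^\infty(\Tor^d)$ with $\langle J\rangle=0$
which are supported in $E^{-1}(I_0)$ for some regular $I_0$. The functions
$\phi(E)+J$, with $\phi\in C_c^\infty$ and $J\in\cJ$, are dense in real
$L^2(\Tor^d)$.

Both terms in Theorem \ref{thm1} are bounded by $\|f\|_2\|g\|_2$, so we may take
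$f=\be_y$ and $g=\be_x$. The maps $F\mapsto F(t)$ and $F\mapsto F_T$ do not
increase $\|\cdot\|_\tau$. By density and \eqref{cons}, it therefore suffices to
prove, for $J\in\cJ$ and $J_T=e^{-2\pi\nu(E)T}J$, that
\begin{equation}\label{goal}
\sup_{0\le t\le t_*}\Exp\,|J(t)_{xy}-(J_{\eta^2t})_{xy}|^2\to0 .
\end{equation}

The Dyson expansion in $h_0$ shows that, uniformly in the potential, replacing
$\Z^d$ by $\Lambda$ changes $U_t^*\be_x$ by at most $(Ct/L)^{cL}$. The same bound
holds for the part of this vector at distance more than $L/4$ from $x$. Since the
kernel of $J$ decays rapidly, we may prove \eqref{goal} on $\Lambda$, with
$h=h_{\eta^2}$. All random quantities below are bounded by a fixed power of $N$.
Exceptional events thus contribute negligibly to expectations, and we omit them.

We fix regular sets $I\subset\operatorname{int}I'$ and a function
$0\le\chi\le1$ in $C_c^\infty(\operatorname{int}I)$ with $\chi(E)J=J$. For
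$s_1\in[\eta^2/2,\eta^2]$, $1/t_*\le\e\le C\eta^2$ and $\alpha\in I$, let
\begin{equation}\label{scalar}
M=M_s(\alpha)=\big(h_s-\alpha-i\e-(s_1-s)m(\alpha)\big)^{-1},\qquad 0\le s\le s_1 .
\end{equation}
It\^o's formula gives
\begin{equation}\label{ito}
dM=-M\,dV\,M+M\theta M\,ds,\qquad \theta=\diag M-m(\alpha).
\end{equation}
Theorem \ref{thm4}(i), on $I'$, applies to $M$ and gives $\|\theta\|\le C\delta$.

\subsection{The kinetic time scale}

Let $\mu_s$ be the even positive measure defined by
$\tau(Je^{-ith_s}Je^{ith_s})=\int e^{-it\xi}d\mu_s(\xi)$.

\begin{lemma}\label{lem-kin}
For any choice of $s_1\in[\eta^2/2,\eta^2]$, the image of $\mu_{s_1}$ under
$\xi\mapsto\xi/s_1$ converges weakly to the atomless measure with Fourier
transform $\int dp\,J^2e^{-2\pi\nu(E)|T|}$. Moreover,
$\Exp J(T/\eta^2)_{xy}\to(J_T)_{xy}$, locally uniformly in $T\ge0$.
\end{lemma}

\begin{proof}
Fix $b>0$ and take $\e=bs_1$ in \eqref{scalar}. Then $\|M\|\le C\eta^{-2}$ and
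$\|M\be_x\|_2\le C\eta^{-1}$. Let $D_x$ be the diagonal matrix with entries
$M_{wx}$. We have $\|D_xM\|\le C\delta\eta^{-2}$. Indeed, the rows with $|w-x|>r$
contribute at most $C\delta\|M\|$, and the remaining rows have Hilbert--Schmidt
norm at most $C|\log\eta|\,r^{d/2}\eta^{-1}$.

By \eqref{ito}, the vector $Y_x=(MJM^*)_{xx}$ satisfies
\[
dY=(M\circ\overline M)Y\,ds+O(\delta\eta^{-4})\,ds+d\cN ,
\]
where $\cN_x$ is a martingale whose quadratic variation has rate at most
$C\|D_xM\|^2\eta^{-2}\le C\delta^2\eta^{-6}$. At $s=0$, $Y_x$ is a Riemann sum
for an integral which vanishes because $\langle J\rangle=0$. Since
$\|M\circ\overline M\|\le C\eta^{-2}$, Gronwall's inequality gives
$\Exp|Y_x|^2\le C\delta^2\eta^{-4}$. Consequently
\[
\frac d{ds}\tau(JMJM^*)=\Exp\big[(M^*JM)_{xx}Y_x\big]+O(\delta\eta^{-4})
=O(\delta\eta^{-4}).
\]
With $R=(h_{s_1}-\alpha-i\e)^{-1}$ we obtain, uniformly for $\alpha\in I$,
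\[
s_1\tau(JRJR^*)=\int\frac{s_1J(p)^2\,dp}{|E(p)-\alpha-s_1(ib+m(\alpha))|^2}+O(\delta)
\longrightarrow\frac{\pi\nu(\alpha)\langle J^2\rangle(\alpha)}{b+\pi\nu(\alpha)} .
\]
For $\alpha\notin I$, we use $J=J\chi(h_0)$ and \eqref{cons} to get
\[
s_1\int_{I^c}d\alpha\,\|JR\|_\tau\|JR^*\|_\tau\le Cs_1(1+\eta^2/\e)\to0 .
\]
By Plancherel's theorem,
\[
\int\frac{2b\,d\mu_{s_1}(\xi)}{4b^2+(\xi/s_1)^2}
=\frac{s_1}{2\pi}\int d\alpha\,\tau(JRJR^*)
\longrightarrow\int\frac{J^2\,dp}{2b+2\pi\nu(E)} .
\]
These integrals, for $b>0$, determine an even measure, and the total masses
converge. This proves the first claim. The limit is a mixture of Cauchy laws, so
it has no atoms.

It follows that $\tau(JJ(T/\eta^2))\to\int JJ_T$ locally uniformly. The form
$\tau(J'J(t))$ is symmetric in $J,J'\in\cJ$, as one sees by transposing and then
reflecting $x\mapsto-x$. By polarization, $\tau(J'J(T/\eta^2))\to\int J'J_T$. By
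\eqref{cons}, also $\tau(\phi(h_0)J(t))\to0=\int\phi(E)J_T$. Density gives the
second claim.
\end{proof}

\subsection{Fluctuations}

The last part of the noise has little effect on a single matrix element.

\begin{lemma}\label{lem-fl}
If $0\le t\le t_*$, $0\le s_0\le\eta^2$ and $(\eta^2-s_0)t\le A$, then
\[
\Exp\,\big|J(t)_{xy}-\Exp[J(t)_{xy}\,|\,\cF_{s_0}]\big|^2\le C(A\delta^2+\eta).
\]
\end{lemma}

\begin{proof}
Let $\e=\min(\eta^2,1/t)$ and $R=(h-\alpha-i\e)^{-1}$, and abbreviate
$\chi=\chi(h)$. Since $\Im R\ge0$, $\int d\alpha\,\Im R=\pi$ and
$\Im R_{ww}\le C$ on $I'$, the Schwarz inequality gives
\begin{equation}\label{smooth}
\int_{I'}d\alpha\,|(\Im R\,\phi)_w|^2\le C\|\phi\|_2^2 .
\end{equation}
Fourier transforming the Poisson kernel, we find for $t'\ge0$
\[
e^{-\e t'}\chi U_{t'}=\frac1\pi\int d\alpha\,\chi(\alpha)e^{-it'\alpha}\Im R+O(\e).
\]
Plancherel's theorem, \eqref{smooth} and Theorem \ref{thm4}(i) now yield
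\begin{equation}\label{time}
\int_0^tdt'\,|(\chi U_{t'}\phi)_w|^2\le C\|\phi\|_2^2,\qquad
\int_0^tdt'\,|(\chi U_{t'})_{xw}|^2\le C\delta^2\quad(|x-w|>r).
\end{equation}

By \eqref{cons}, we may replace $J(t)_{xy}$ by
$X=(\chi U_t\chi J\chi U_t^*\chi)_{xy}$. We estimate $\sum_w|\partial_wX|^2$,
where $\partial_w$ differentiates in the potential at $w$. Derivatives of the
factors $\chi$ contribute $O(1)$. This follows from the Fourier representation of
$\chi$, Duhamel's formula, and $\sum_w|\phi_w\psi_w|^2\le\|\phi\|_2^2\|\psi\|_2^2$.
The derivative of $U_t$ gives
\[
-i\int_0^tdt'\,(\chi U_{t-t'})_{xw}\,(\chi U_{t'}\phi)_w,
\qquad\phi=J\chi U_t^*\chi\be_y .
\]
We apply the Schwarz inequality in $t'$. By \eqref{time} and unitarity, the sites
$|w-x|>r$ contribute at most $C\delta^2t$ to the sum of squares. The other sites
contribute at most $Cr^d=C/\eta$. The factor $U_t^*$ is treated in the same way.
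The Gaussian Poincar\'e inequality for $V_{\eta^2}-V_{s_0}$ bounds the expected
conditional variance by $C(\eta^2-s_0)(\delta^2t+\eta^{-1})$.
\end{proof}

\subsection{Absence of revivals}

Averaging over the same part of the noise already makes $J(t)$ small.

\begin{lemma}\label{lem-long}
Let $\eta\to0$ with $t\le t_*$ and $\eta^2t\to\infty$. Fix $A\ge1$, and let
$s_0=\eta^2-A/t$ and $W=\Exp[J(t)\,|\,\cF_{s_0}]$. Then
$\limsup\|W\|_\tau^2\le Ce^{-cA}$, with $C,c>0$ independent of $A$.
\end{lemma}

\begin{proof}
We use \eqref{scalar} with $\e=1/t$, $s_1=\eta^2$ and $s\in[s_0,s_1]$, and define
\[
\Phi_s=\int d\alpha\,\chi(\alpha)e^{-it\alpha}M_s(\alpha)
=i\int_0^\infty dt'\,e^{-it'h_s-\e t'}
\int d\alpha\,\chi(\alpha)\,e^{it'(s_1-s)m(\alpha)}e^{i(t'-t)\alpha}.
\]
Since $\Im m\ge c$ on $I$, two integrations by parts bound the inner integral by
$C(1+|t'-t|)^{-2}e^{-ct'(s_1-s)}$. Hence $\|\Phi_s\|\le C$ and
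$\|\Phi_{s_0}\|\le Ce^{-cA}+C\e$. Fourier inversion gives
$\Phi_{s_1}=2\pi ie^{-1}\chi(h)U_t+O(\e)$.

Let $\varphi(s)=\tau(W\Phi_sJ\Phi_s^*)$. Using $\|W\|\le\|J\|$ and \eqref{cons},
we have
\[
\varphi(s_1)=(2\pi/e)^2\|W\|_\tau^2+o(1),\qquad|\varphi(s_0)|\le Ce^{-cA}+o(1).
\]
Since $s_1-s_0=A\e$, it remains to show that $\varphi'(s)=o(1/\e)$ uniformly in
$s$. From here on, constants may depend on $A$.

The spectral theorem gives $\int_Id\alpha\,\|M\phi\|_2^2\le C\|\phi\|_2^2/\e$, and
likewise for $M^*$. The drift in \eqref{ito} therefore contributes $O(\delta/\e)$
to $\varphi'$. As $W$ is $\cF_{s_0}$-measurable, the only other contribution is
the It\^o term
\begin{equation}\label{ladder}
\iint d\alpha\,d\alpha'\,\chi(\alpha)\chi(\alpha')e^{-it(\alpha-\alpha')}\,
\Exp\big[(M'^*WM)_{00}\,(MJM'^*)_{00}\big],
\end{equation}
where $M'=M_s(\alpha')$. We bound it by the Schwarz inequality.

Let $R(\beta)=(h_s-\beta-i\e/2)^{-1}$ and
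$\zeta=\alpha+i\e/2+(s_1-s)m(\alpha)$. Poisson's formula gives
\[
M(\alpha)=\frac1\pi\int d\beta\,\frac{\Im R(\beta)}{\beta-\zeta}
=M^{\rm in}+M^{\rm out},
\]
where we split into $\beta\in I'$ and $\beta\notin I'$. For $\alpha\in I$ we have
$\|M^{\rm out}\|\le C$. The kernel $(\beta-\zeta)^{-1}$ differs from
$(\beta-\alpha-i\e)^{-1}$ by at most $C\e/((\beta-\alpha)^2+\e^2)$, so it defines
a bounded operator $L^2(\R)\to L^2(I)$. Hence \eqref{smooth}, applied to $h_s$,
gives $\int_Id\alpha\,|(M\phi)_0|^2\le C\|\phi\|_2^2$. The same holds for
$M^{\rm in}$ and for the adjoints. It follows that
\begin{align}
\iint_{I^2}|(M'^*WM)_{00}|^2&\le C\int_I\|WM\be_0\|_2^2\le C/\e,\label{Wb}\\
\iint_{I^2}|(MJM'^*)_{00}|^2&\le C+C\iint_{I'^2}d\beta\,d\beta'\,|Y_0|^2,\label{Jb}
\end{align}
where $Y_x=(\Im R\,J\,\Im R')_{xx}$ and $R'=R(\beta')$.

Consider the positive semidefinite form
$q(X,X')=N^{-1}\Tr(X^*\,\Im R\,X'\,\Im R')$. Viewing $Y$ as a diagonal matrix, we
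have
\[
q(Y,J)=N^{-1}\|Y\|_2^2,\qquad
q(Y,Y)\le\|\Im R\circ\Im R'\|\,N^{-1}\|Y\|_2^2 .
\]
The Schwarz inequality for $q$ gives
$N^{-1}\|Y\|_2^2\le\|\Im R\circ\Im R'\|\,q(J,J)$.

Under the measure $\Exp q(J,J)\,d\beta\,d\beta'$, the difference $\beta-\beta'$
has distribution $\pi^2\mu_s*P_\e$, where $P_\e$ is the Cauchy law of width $\e$.
By Theorem \ref{thm4}(ii) and the remark after it, for every $B$,
\[
\e\iint_{I'^2}\Exp|Y_0|^2\le
C\,(\mu_s*P_\e)\big\{|\xi|\notin[\eta^2/B,B\eta^2]\big\}
+C_B\big(\e/\eta^2+\delta^{1/2}\big).
\]
We let $\eta\to0$ and then $B\to\infty$. Since $\e/\eta^2\to0$, Lemma
\ref{lem-kin} shows that the left side tends to zero, uniformly in $s$. With
\eqref{Wb} and \eqref{Jb}, this shows that \eqref{ladder} is $o(1/\e)$.
\end{proof}

\subsection{Conclusion}

It suffices to prove \eqref{goal} along sequences with $t\le t_*$ and
$\eta^2t\to T\in[0,\infty]$. If $T<\infty$, we use Lemma \ref{lem-kin}, together
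with Lemma \ref{lem-fl} for $s_0=0$. If $T=\infty$, then
$\|J_{\eta^2t}\|_{L^2}\to0$. Lemmas \ref{lem-fl} and \ref{lem-long} give
$\limsup\Exp|J(t)_{xy}|^2\le Ce^{-cA}$ for every $A$. This proves Theorem
\ref{thm1}.\qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

For every realization of the potential, $\rho_t$ is quasifree. The correlation
function in Theorem \ref{thm2} is thus the determinant of the two-point functions
\eqref{two}. These are bounded, and the determinant is Lipschitz on bounded sets.
Hence Theorem \ref{thm2} follows from Theorem \ref{thm1}.

For Theorem \ref{thm3}(i), we approximate $F_0$ in $L^2$ by $\phi(E)$ and use
\eqref{cons}, which holds for all $t$. The determinant argument then applies
without change.

For part (ii), we reduce to $F_0=J\in\cJ$ as in Section \ref{ss-red}, staying on
$\Z^d$. The Boltzmann term is negligible, since $\|J_T\|_{L^2}$ decreases to zero.
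The map $X\mapsto X(t)$ is a strongly continuous unitary group for
$\|\cdot\|_\tau$. Let $\mu$ be the spectral measure of $J$. Then
\[
\Exp J(t)_{xy}=\int e^{-it\xi}\psi(\xi)\,d\mu(\xi),\qquad\|\psi\|_{L^2(\mu)}\le1 .
\]
We majorize the indicator of $[t_0,t_0+\ell]$ by a rescaled translate of a fixed
Schwartz function with Fourier support in $[-1,1]$. The Schur test gives
\[
\frac1\ell\int_{t_0}^{t_0+\ell}dt\,|\Exp J(t)_{xy}|^2
\le C\sup_\xi\mu\big([\xi-1/\ell,\xi+1/\ell]\big).
\]
By \eqref{goal} and L\'evy's continuity theorem, $\mu$ rescaled by $\eta^{-2}$
converges weakly to the atomless measure of Lemma \ref{lem-kin}. As
$\eta^2\ell\to\infty$, the right side tends to zero.\qed

\section{Proof of Theorem \ref{thm4}}\label{sec-ll}

\subsection{The free resolvent}

In this subsection, $\alpha\in I$ and $z,z'=\alpha+O(\eta^2)$, with imaginary
parts comparable to $\eta^2$. The following lemma fixes the constant $a$.

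\begin{lemma}\label{lem-sub}
There is $a=a(d)\in(0,1]$ such that, for every
$g(p)=\sum_j(a_j\cos2\pi p_j+b_j\sin2\pi p_j)$ with real coefficients and
$\sum_j(a_j^2+b_j^2)=1$, and every $\beta>0$,
\[
\int_{|g|\le\beta}\frac{dp}{|E(p)-z|}\le C\beta^a|\log\eta| .
\]
\end{lemma}

\begin{proof}
We use the standard consequence of the Remez inequality that a trigonometric
polynomial $P$ of degree at most two in each of at most $d$ variables satisfies
$|\{|P|\le\beta\|P\|_\infty\}|\le C\beta^a$, with $a=a(d)$. This handles the
region where $E(p)$ lies outside a regular neighborhood of $I$. It remains to show
that $\int_{|g|\le\beta}dp\,\delta(E(p)-\alpha')\le C\beta^a$ for $\alpha'$ in
that neighborhood.

The level set is covered by the sets $|\sin2\pi p_j|\ge c$; take $j=d$. There the
measure is bounded by $C\,dp_1\cdots dp_{d-1}$ on each of two branches, and
$\cos2\pi p_d=u:=\alpha'-\sum_{j<d}\cos2\pi p_j$. Let $g'$ be the part of $g$ with
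$j<d$. The polynomial
\[
P=(g'+a_du)^2-b_d^2(1-u^2)
\]
satisfies $|P|\le C|g|$ on the level set. We claim that $P\not\equiv0$. If
$b_d\ne0$, then $P\equiv0$ would force $|u|\le1$, whereas
$\max|u|=|\alpha'|+d-1>1$. If $b_d=0$, it would force $g'+a_du\equiv0$. The mean
of this function is $a_d\alpha'$, so $a_d=0$ and $g=0$, a contradiction. By
compactness $\|P\|_\infty\ge c$, and the Remez bound applies.
\end{proof}

\begin{lemma}\label{lem-free}
Let $G=(h_0-z)^{-1}$ and $G'=(h_0-z')^{-1}$ on $\Lambda$.

{\rm(i)} $G_{xx}=m(\alpha)+O(\eta^2)$ and $|G_{xy}|\le C|\log\eta|$. If
$|x-y|>r$, then $|G_{xy}|\le\delta^3$.

{\rm(ii)} The symbol of $G\circ\overline{G'}$ at $|k|\ge\eta^{3/2}$, and the
symbol of $G\circ G'$ at all $k$, are bounded in modulus by $\delta\eta^{-2}$.
\end{lemma}

\begin{proof}
The kernel on $\Z^d$ is $O(\eta^{-2}e^{-c\eta^2|x|})$. Periodization thus causes
negligible errors, and we work on $\Z^d$.

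In (i), only the last bound needs proof. Choose $i$ with $|x_i|$ maximal, and
$j\ne i$. The vector field $\sin(2\pi p_j)\partial_i-\sin(2\pi p_i)\partial_j$ is
divergence free and annihilates $E$. It maps $x\cdot p$ to
$(x_i^2+x_j^2)^{1/2}g$, with $g$ as in Lemma \ref{lem-sub}. We cut off smoothly at
$|g|\sim\beta$ and integrate by parts once, to get
\[
|G_{0x}|\le C|\log\eta|\big(\beta^a+\beta^{-2}|x|^{-1}\big).
\]
The choice $\beta=|x|^{-1/3}$ gives the claim.

The symbols in (ii) are $\int dp\,(E(p)-z)^{-1}(E(p+k)-z'')^{-1}$, with
$z''=\overline{z'}$ or $z'$. Let $|k|\ge\eta^{3/2}$. Then $E(p+k)-E(p)=c_kg$, with
$c_k\ge c|k|$ and $g$ as above. Where $|g|>\eta^{1/4}$, one of the two
denominators is at least $c\eta^{7/4}$. On the complement we use Lemma
\ref{lem-sub}. The total is at most
$C|\log\eta|(\eta^{-7/4}+\eta^{-2+a/4})\le\delta\eta^{-2}$.

For $|k|<\eta^{3/2}$ and $z''=z'$, the symbol equals
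\[
\int_0^1dy\int dp\,\big(yE(p)+(1-y)E(p+k)-yz-(1-y)z'\big)^{-2}.
\]
The function $yE+(1-y)E(\cdot+k)$ has a uniformly smooth density of states near
$I$, so the inner integral is $O(1)$.
\end{proof}

\subsection{Choosing the constants}

Let $\Theta=\log N$, which is comparable to $\eta^{-\kappa}$. We write $X\prec Y$,
or $X=O_\prec(Y)$, if $|X|\le C\Theta^{C_0}Y$ with an absolute exponent $C_0$.
Finitely many exponents occur below. We choose $\kappa=\kappa(d)$ so small that
$\Theta^{C_0}\le\delta^{-1/10}$ for all of them, when $\eta$ is small. Note also
that $\eta\le\delta^4$.

Since w.h.p.\ bounds survive a union over polynomially many parameters, a net
argument reduces the theorem to fixed $\alpha,\alpha',\e$. We denote the given
value of $s$ by $s_1$.

\subsection{The flow}

Let $m=m(\alpha)$ and $\Gamma=\Im m$. For $0\le s\le s_1$, put
\[
\sigma=\e/\Gamma+s_1-s,\qquad\alpha_1=\alpha-\e\Re m/\Gamma .
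\]
The initial value $\sigma_0$ is comparable to $\eta^2$, and
$\int_0^{s_1}ds/\sigma\le C\Theta$. We define a diagonal matrix $u=u_s$ and a
resolvent $M=M_s$ by
\begin{equation}\label{flow}
M=(h_s-\alpha_1-\sigma u)^{-1},\qquad
\sigma\dot u=\Theta\,\zeta,\qquad\zeta=\diag M-u,\qquad u_0=m .
\end{equation}
The equation for $u$ is the feedback. It is solvable as long as $\Im u>0$. The
initial value $M_0=G$ is a free resolvent as in Lemma \ref{lem-free}, and It\^o's
formula gives
\begin{equation}\label{ito2}
dM=-M\,dV\,M+M\theta M\,ds,\qquad\theta=(1+\Theta)\zeta .
\end{equation}
Until Section \ref{ss-two}, we use only that $\alpha_1=\alpha+O(\eta^2)$ is real.

Let $v=\Im u/\Gamma$, $S=M\circ M$ and $K=M\circ\overline M$. The Ward identity
reads
\begin{equation}\label{ward}
\overline MvM=\frac{\Im M}{\sigma\Gamma}.
\end{equation}
For real $\phi$, we define the Dirichlet form
\[
\cE(\phi)=\langle\phi,\cL\phi\rangle
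=\frac12\sum_{x,y}v_xv_yK_{xy}(\phi_x-\phi_y)^2 .
\]
By \eqref{ward}, $\cL=\mathsf d-vKv$, where $\mathsf d$ is diagonal with entries
$v_x\Im M_{xx}/(\sigma\Gamma)$.

At $s=0$, the operator $\sigma_0\cL$ is the multiplier
$\lambda(k)=\sigma_0\sum_x|G_{0x}|^2(1-\cos2\pi k\cdot x)\le3$. By Lemma
\ref{lem-free}, $\lambda=1+O(\delta)$ for $|k|\ge\eta^{3/2}$. Since
$\lambda(nk)\le n^2\lambda(k)$, it follows that $\lambda\ge c\eta^{-3}|k|^2$ for
$|k|<\eta^{3/2}$.

We compare $\cL$ with the multiplier $\cL^0$ which vanishes at $k=0$ and is given
for $k\ne0$ by
\[
\cL^0=\frac1{\sigma\gamma},\qquad
\gamma=1+\frac\sigma{\sigma_0}\Big(\frac1\lambda-1\Big).
\]
It has the same initial value as $\cL$, and it solves
$\dot\cL^0=\frac2\sigma\cL^0-(\cL^0)^2$. Moreover,
\begin{equation}\label{gamma}
\tfrac13\le\gamma\le1+C\delta+\cG,\qquad
\cG(k)=\frac{C\sigma\eta}{|k|^2}\mathbf 1(0<|k|<\eta^{3/2}),\qquad
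\frac1N\sum_k\cG(k)\prec\sigma\eta .
\end{equation}
The last bound uses $d\ge2$.

Let $\cE^0$ be the form of $\cL^0$. We record two consequences of \eqref{gamma}.
First, if $\psi$ has mean zero and $\cE^0(\psi)\le1$, then
\begin{equation}\label{split}
\psi=\psi'+\psi'',\qquad\|\psi'\|_2^2\le C\sigma,\qquad
\|\psi''\|_\infty^2\prec\sigma^2\eta .
\end{equation}
To see this, split the Fourier modes into $\cG\le1$ and $\cG>1$, and use the
Schwarz inequality on the latter. Second, $|e^{2\pi ik\cdot y}-1|^2\gamma\le C$
for $|y|\le r$, so that
\begin{equation}\label{shift}
\|\phi(\cdot+y)-\phi\|_2^2\le C\sigma\,\cE^0(\phi),\qquad|y|\le r .
\end{equation}

\subsection{The stopping time}

On the space of mean zero functions, let $X=(\cL^0)^{-1/2}\cL(\cL^0)^{-1/2}-1$. We
stop the flow when equality is first reached in one of
\begin{equation}\label{boot}
\|u-m\|\le\delta,\qquad\max_{x,y}|M_{xy}-G_{xy}|\le\delta,\qquad
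\|\sigma S\|\le\tfrac14,\qquad\|X\|\le\delta^{1/2}.
\end{equation}
All four inequalities are strict at $s=0$. We will improve each of them, w.h.p.,
up to the stopping time.

Under \eqref{boot}, we have $v=1+O(\delta)$, $\sigma\mathsf d=1+O(\delta)$, and
\begin{equation}\label{basic}
\|M\|\le\frac C\sigma,\qquad\sum_yK_{xy}\le\frac{1+C\delta}\sigma,\qquad
\|\theta\|+\sigma\|\dot u\|\prec\delta .
\end{equation}
Furthermore, $|M_{xy}|\le2\delta$ for $|x-y|>r$. In each row, the remaining
entries are $O_\prec(1)$, and their number is at most $Cr^d\le C\eta/\sigma$.

Let $D_w$ be the diagonal matrix with entries $M_{xw}$, and let $M'$ be any
symmetric matrix with $\|M'\|\le C/\sigma$ and $\|M'\be_x\|_2^2\le C/\sigma$. We
separate the sites within distance $r$ from the others, using the
Hilbert--Schmidt norm for the former in the first bound. This gives
\begin{equation}\label{gain}
\|D_wM'\|=\|M'D_w\|\prec\frac\delta\sigma,\qquad
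\sum_y|M_{xy}|^4\prec\frac{\delta^2}\sigma,\qquad
\sum_y|M_{xy}|^6\prec\frac{\delta^4}\sigma .
\end{equation}

We use the following form of the matrix Freedman inequality; compare \cite{Tr}.

\begin{lemma}\label{lem-mart}
Let $\cN_s=\int_0^s\sum_wA_w\,dV_w$, with adapted square matrices $A_w$ of size at
most $N$. Assume that $\sum_wA_wA_w^*$ and $\sum_wA_w^*A_w$ have norm at most
$\beta^2\sigma^{-j}$, where $\beta$ is deterministic and $j\in\{1,3\}$. Then
w.h.p., $\|\cN_s\|\prec\beta\sigma^{(1-j)/2}$ for all $s\le s_1$.
\end{lemma}

\begin{proof}
By Hermitian dilation, we may assume $A_w=A_w^*$. Let
$q_s=\int_0^s\beta^2\sigma^{-j}$. The second derivative of $\Tr e^{\cN}$ in the
direction $A$ is at most $\Tr(A^2e^{\cN})$. Hence
$e^{-y^2q_s/2}\Tr e^{y\cN_s}$ is a supermartingale for every real $y$. The maximal
inequality shows that $\sup_{s'\le s}\|\cN_{s'}\|\le\Theta\sqrt{q_s}$ outside an
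event of probability $4Ne^{-\Theta^2/2}$. We apply this once on each dyadic scale
of $\sigma$.
\end{proof}

Whenever we apply the lemma, the martingale is stopped as soon as \eqref{boot}, or
a previously established bound on its coefficients, fails.

\subsection{Entrywise products}

Let $M'$ be $M$, or a second flow \eqref{flow} with the same $V,m,\sigma$ and
another value of $\alpha_1$, or the complex conjugate of such a flow. We stop at
the smaller of the two stopping times. Put $P=M\circ M'$.

\begin{lemma}\label{lem-prod}
Suppose that the symbol of $P_0$ satisfies $|1-s\widehat P_0|\ge c$ for
$0\le s\le\sigma_0$. Then w.h.p., $\|P_s\|\le C\|P_0\|+O_\prec(\delta/\sigma)$.
\end{lemma}

\begin{proof}
With primes referring to $M'$, equation \eqref{ito2} gives
\[
dP=P^2ds+\sum_wD_wM'D_w\,(\theta_wds-dV_w)+\sum_wD_w'MD_w'\,(\theta_w'ds-dV_w).
\]
By \eqref{basic}, $\sum_wD_w^*D_w\le C/\sigma$. The drifts containing $\theta$ or
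$\theta'$ therefore have norm $O_\prec(\delta\sigma^{-2})$. By \eqref{gain}, Lemma
\ref{lem-mart} applies to the noise with $j=3$ and $\beta\prec\delta$. Hence
\[
P_s=P_0+\int_0^sP^2+O_\prec(\delta/\sigma).
\]
The solution without the error term is $P_0(1-sP_0)^{-1}$, which has norm at most
$C\|P_0\|\le C\eta^{-2}$. The norm $y_s$ of the difference obeys
\[
y_s\le\int_0^s(C\eta^{-2}y+y^2)+O_\prec(\delta/\sigma).
\]
As long as $y\le\delta^{1/2}/\sigma$, we have $\int y^2\le\delta/\sigma$, and
Gronwall's inequality gives $y\prec\delta/\sigma$. By continuity, this persists.
\end{proof}

For $M'=M$, Lemma \ref{lem-free}(ii) gives $\|P_0\|\le\delta\eta^{-2}$. We
conclude that
\begin{equation}\label{Simp}
\|\sigma S\|\prec\delta .
\end{equation}

\subsection{The Dirichlet form}

The argument above does not apply to $K$, whose long wavelength modes are
unstable. We measure the errors relative to $\cL^0$ instead, and prove that w.h.p.
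\begin{equation}\label{Ximp}
\|X\|\prec\delta .
\end{equation}

By \eqref{ito2},
\[
dK_{xy}=(K^2)_{xy}\,ds
+2\Re\sum_w\overline M_{xy}M_{xw}M_{wy}\,(\theta_wds-dV_w).
\]
The sum over $w$ contributes $\Re\sum_wA_w(\theta_wds-dV_w)$ to $d\cL$, where, for
real $\phi,\psi$,
\[
A_w(\phi,\psi)=\sum_{x,y}v_xv_y\overline M_{xy}M_{xw}M_{wy}
(\phi_x-\phi_y)(\psi_x-\psi_y).
\]
This is unchanged if constants are added to $\phi$ or $\psi$. Put
$\phi^w=\phi-\phi_w$. Expanding the product and using \eqref{ward}, we find
\begin{equation}\label{Aw}
A_w(\phi,\psi)=\frac2{\sigma\Gamma}\sum_xv_xM_{xw}(\Im M_{xw})\,\phi^w_x\psi_x
-2\,(vD_w\phi^w)^{\mathsf T}\,\overline M\,(vD_w\psi).
\end{equation}
Note that $\sum_w\|D_w\phi^w\|_2^2\le C\cE(\phi)$.

\emph{The drift.} Taking $\psi=\phi^w$ in \eqref{Aw} gives
$\sum_w|A_w(\phi,\phi)|\le C\sigma^{-1}\cE(\phi)$. The term containing $\theta$ is
thus $O_\prec(\delta/\sigma)\cL$ in the sense of forms. The same holds for the
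terms containing $\dot v$, by \eqref{basic}.

The term $K^2$ gives the conductances $vK^2v$. Entrywise, these equal
$(1+O(\delta))\sigma^{-1}\mathsf c\,\mathsf d^{-1}\mathsf c$, where
$\mathsf c=vKv=\mathsf d-\cL$. The matrix $\mathsf c\,\mathsf d^{-1}\mathsf c$ has
row sums $\mathsf d$, so its graph Laplacian is $2\cL-\cL\mathsf d^{-1}\cL$. Since
$0\le\cL\le C/\sigma$, we arrive at
\begin{equation}\label{dL}
d\cL=\Big(\frac2\sigma\cL-\cL^2+O_\prec(\delta/\sigma)\cL\Big)ds
-\sum_w\Re A_w\,dV_w .
\end{equation}

\emph{The noise.} Let $\psi$ have mean zero and $\cE^0(\psi)\le1$. We decompose it
as in \eqref{split}, and observe that $\|D_w\psi''\|_2^2\prec\sigma\eta$. By
\eqref{gain}, the second term of \eqref{Aw} is
$O_\prec(\delta\sigma^{-1/2}\|D_w\phi^w\|_2)$. In the first term, the same bound
holds for the contribution of $\psi''$, and for that of $\psi'$ at $|x-w|>r$.
Estimating the remaining sites directly, we get
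\[
|A_w(\phi,\psi)|^2\prec\frac{\delta^2}\sigma\|D_w\phi^w\|_2^2
+\frac1\sigma\sum_{|x-w|\le r}(\phi_x-\phi_w)^2 .
\]
We sum over $w$, using \eqref{shift}, $\cE\le2\cE^0$ and $r^d\sigma\le C\eta$:
\[
\sum_w\sup_{\cE^0(\psi)\le1}|A_w(\phi,\psi)|^2\prec\frac{\delta^2}\sigma\,\cE^0(\phi).
\]
This says that the symmetric matrices
$\widetilde A_w=(\cL^0)^{-1/2}(\Re A_w)(\cL^0)^{-1/2}$ satisfy
$\|\sum_w\widetilde A_w^2\|\prec\delta^2/\sigma$. By Lemma \ref{lem-mart}, the
martingale $\cN=-\int\sum_w\widetilde A_w\,dV_w$ obeys $\|\cN\|\prec\delta$.

\emph{Stability.} From \eqref{dL} and the equation for $\cL^0$, we obtain
\[
dX=\Big(-\tfrac12(\cL^0X+X\cL^0)-X\cL^0X+O_\prec(\delta/\sigma)\Big)ds+d\cN .
\]
Here $0\le\cL^0\le3/\sigma$, so $\|X\cL^0X\|\le3\delta/\sigma$ by \eqref{boot}.
Thus $\widetilde X=X-\cN$ starts at zero and solves
\[
\frac{d\widetilde X}{ds}
=-\tfrac12(\cL^0\widetilde X+\widetilde X\cL^0)+O_\prec(\delta/\sigma).
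\]
The linear evolution contracts the operator norm, because $\cL^0\ge0$. This proves
\eqref{Ximp}.

\subsection{Fourth moments}

Let $\Pi$ be the projection onto the constants. By \eqref{Ximp}, \eqref{gamma} and
$1-1/\gamma\le\gamma-1$,
\[
\sigma\,vKv=\sigma\mathsf d-\sigma\cL\le O_\prec(\delta)+\cG+\Pi .
\]
The matrix entries of $\cG+\Pi$ are $O_\prec(\sigma\eta)$, since
$1/N\le\sigma\eta$. Hence
\[
\langle\phi,K\phi\rangle\prec\frac\delta\sigma\|\phi\|_2^2+\eta\|\phi\|_1^2 .
\]
For $\phi=K\be_x$, the bounds \eqref{basic} and \eqref{gain} give
$(K^3)_{xx}\prec\delta^3\sigma^{-2}$.

Let $Q_x=\sum_y|M_{xy}|^4$ and $\psi_y=|M_{xy}|^2\overline M_{xy}$. Then
\[
dQ_x=4\Re\sum_w(D_xM\psi)_w\,(\theta_wds-dV_w)+O\big((K^3)_{xx}\big)\,ds .
\]
By \eqref{gain}, $\|\psi\|_2^2\prec\delta^4/\sigma$. The drift containing $\theta$
is at most $4\|\theta\|\,\|M\be_x\|_2\|M\|\,\|\psi\|_2\prec\delta^3\sigma^{-2}$.
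The noise has quadratic variation rate
$O(\|D_xM\|^2\|\psi\|_2^2)\prec\delta^6\sigma^{-3}$. Initially,
$Q_x\prec\delta^3/\sigma_0$ by Lemma \ref{lem-free}(i). We conclude that w.h.p.
\begin{equation}\label{Qimp}
\max_xQ_x\prec\delta^3/\sigma .
\end{equation}

\subsection{The matrix elements}

The martingale part of $M_{xy}$ has quadratic variation rate
$(K^2)_{xy}\le(Q_xQ_y)^{1/2}$. By \eqref{Qimp} and Lemma \ref{lem-mart}, it is
$O_\prec(\delta^{3/2})$. Viewing $\zeta$ as a vector, we get from \eqref{flow} and
\eqref{ito2}
\[
d\zeta=\frac1\sigma\big((1+\Theta)\sigma S-\Theta\big)\zeta\,ds+d\cN,\qquad
\|\cN\|_\infty\prec\delta^{3/2},\qquad\zeta_0=O(\eta^2).
\]
The matrix $\sigma S$ has norm at most $1/4$ on $\ell^2$, and at most $1+C\delta$
on $\ell^\infty$. By the Riesz--Thorin theorem, its norm on $\ell^\Theta$ is at
most
\[
4^{-2/\Theta}(1+C\delta)\le1-1/\Theta .
\]
Thus $(1+\Theta)\sigma S$ has norm at most $\Theta$ on $\ell^\Theta$, and the
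linear evolution contracts that norm. This is the purpose of the feedback.

Since $\Theta=\log N$, the norms of $\ell^\Theta$ and $\ell^\infty$ agree up to a
factor $e$. Duhamel's formula for $\zeta-\cN$ gives
$\|\zeta\|_\infty\prec\delta^{3/2}$. Therefore $\|\theta\|\prec\delta^{3/2}$ and
$\|u-m\|\prec\delta^{3/2}$. Finally,
$|(M\theta M)_{xy}|\le C\|\theta\|/\sigma$, so that
$|M_{xy}-G_{xy}|\prec\delta^{3/2}$.

Together with \eqref{Simp} and \eqref{Ximp}, this strictly improves all of
\eqref{boot}. Hence, w.h.p., the flow reaches $s_1$ without being stopped.

\subsection{Two energies, and conclusion}\label{ss-two}

At $s=s_1$, we have $\sigma=\e/\Gamma$ and $\alpha_1+\sigma m=\alpha+i\e$. Thus
$R-M=R\,\sigma(m-u)M$, which implies
\begin{equation}\label{transfer}
\|(R-M)\be_x\|_2\le C\delta\sigma^{-1/2},\qquad|R_{xy}-M_{xy}|\le C\delta .
\end{equation}
With \eqref{boot} and Lemma \ref{lem-free}(i), this proves part (i) of the
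theorem.

For part (ii), let $\xi=\alpha'-\alpha$, and let $M'$ be the flow with $\alpha_1$
replaced by $\alpha_1+\xi$. It satisfies \eqref{transfer} with $R'=R(\alpha')$.
Lemma \ref{lem-prod} applies to $M\circ M'$, by Lemma \ref{lem-free}(ii). We
verify its hypothesis for $P=M\circ\overline{M'}$.

The initial kernel $P_0(x)=G_{0x}\overline{G'_{0x}}$ is even. The Ward and
resolvent identities give
\[
\sum_x|P_0(x)|\le\frac{1+O(\eta^2)}{\sigma_0},\qquad
\sum_xP_0(x)=\frac{2i\Gamma+O(\eta^2)}{2i\sigma_0\Gamma-\xi}.
\]
Since $|\xi|$ is comparable to $\sigma_0$, the second identity yields
$\sum_x|\Im P_0(x)|\ge c/\sigma_0$. By the triangle inequality in $\R^2$, the
first bound then forces $\sum_x|\Re P_0(x)|\le(1-c')/\sigma_0$. As $P_0$ is even,
\[
\Re\widehat P_0(k)=\sum_x\Re P_0(x)\cos(2\pi k\cdot x)\le(1-c')/\sigma_0 ,
\]
which is the required hypothesis.

Both products thus have norm at most $C\eta^{-2}+O_\prec(\delta/\e)$ at $s=s_1$.
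By \eqref{transfer} and the Schur test, replacing $M,M'$ by $R,R'$ changes them by
$O(\delta/\e)$ in norm. Finally,
\[
\Im R\circ\Im R'=\tfrac12\Re\big(R\circ\overline{R'}-R\circ R'\big)
\]
entrywise. This completes the proof of Theorem \ref{thm4}.\qed

\end{document}
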